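\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Remarks}[theorem]{Remarks}

\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\Cwp}{\mathcal C_{\rm wp}}
\newcommand{\id}{{\rm id}}
\newcommand{\Tr}{{\rm Tr}}

\begin{document}

\title[Tensor product decompositions and properly proximal groups]{Tensor product decompositions of II$_1$ factors arising from weakly amenable, properly proximal groups}
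\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be an icc group that is weakly amenable and properly proximal. We prove that every tensor product decomposition of the II$_1$ factor $L(\G)$ comes, up to unitary conjugacy and amplification, from a direct product decomposition of $\G$. Thus $L(\G)$ is prime exactly when $\G$ is directly indecomposable, and its prime factorizations are unique. Moreover, any group whose factor is stably isomorphic to $L(\G)$ splits in the same way as $\G$. No hyperbolic or tree-like structure is assumed. The theorem applies, for instance, to all non-elementary icc cubulated groups and to all icc groups measure equivalent to them.
\end{abstract}

\maketitle

\section{Introduction}

One of the first questions about a II$_1$ factor is how it can be written as a tensor product. A II$_1$ factor is \emph{prime} if it is not the tensor product of two diffuse factors. The earliest examples were the free group factors, treated by Popa \cite{Po83} for uncountably many generators and by Ge \cite{Ge98} for countably many. Ozawa proved that every icc hyperbolic group gives a prime factor \cite{Oz03}, and Ozawa and Popa showed that a tensor product of such factors has essentially one factorization into primes \cite{OP03}. Peterson \cite{Pe06} and Popa \cite{Po06} found other routes to primeness, based on derivations and on malleable deformations. Many more examples have followed; see \cite{CKP14,DHI16,IM19} and, for relatively hyperbolic groups, the recent preprint \cite{CTY26}.

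\subsection{Statements of main results}
A group factor $L(\G)$ has an evident source of tensor decompositions, namely the direct product decompositions of $\G$. Drimbe, Hoff and Ioana proved that there are no others when $\G$ is icc and measure equivalent to a product of non-elementary hyperbolic groups \cite{DHI16}. The same rigidity was obtained by de Santiago and Pant for poly-hyperbolic groups \cite{dSP17}, and by Chifan, de Santiago and Sucpikarnon for many amalgams, HNN-extensions, poly-amalgams and graph products \cite{CdSS17}.

All these proofs start in the same way. The group comes with some rank one geometry, such as a tree, a hyperbolic quotient or a coupling with hyperbolic groups, and this geometry singles out the subgroups in which the tensor factors must lie. We show that no such structure is needed: two analytic properties of the group are enough.

Let $\Cwp$ be the class of infinite icc groups that are weakly amenable \cite{CH89} and properly proximal \cite{BIP18}. The definitions are recalled in Section \ref{sec:prelim}. These are the hypotheses under which Boutonnet, Ioana and Peterson proved that $L(\G)$ has no Cartan subalgebra \cite{BIP18}.

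\begin{main}\label{A}
Let $\G\in\Cwp$ and suppose that $L(\G)=M_1\ot\cdots\ot M_n$, where the $M_i$ are diffuse factors. Then there exist a decomposition $\G=\G_1\times\cdots\times\G_n$, a unitary $u\in L(\G)$ and scalars $t_i>0$ with $t_1\cdots t_n=1$ such that
\[
M_i^{t_i}=uL(\G_i)u^*\qquad\text{for all }1\leq i\leq n.
\]
\end{main}

This settles both the primeness problem and the unique prime factorization problem for the whole class.

\begin{mcor}\label{Bcor}
Let $\G\in\Cwp$.
\begin{enumerate}
\item $L(\G)$ is prime if and only if $\G$ is not a direct product of two nontrivial groups.
\item Any two tensor product decompositions of $L(\G)$ have a common refinement, up to unitary conjugacy and amplification. In particular, a factorization of $L(\G)$ into finitely many primes is unique up to these operations and the order of the factors.
\end{enumerate}
\end{mcor}

Membership in $\Cwp$ depends only on the stable isomorphism class of $L(\G)$. So Theorem \ref{A} also applies to any other group with the same factor, and it shows that $L(\G)$ remembers the direct product structure of $\G$. The first result of this kind is due to Chifan, de Santiago and Sinclair \cite{CdSS15}, for products of hyperbolic groups.

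\begin{mcor}\label{Ccor}
Let $\G_1,\dots,\G_n\in\Cwp$. Let $\La$ be an arbitrary countable group such that $L(\La)=L(\G_1\times\cdots\times\G_n)^t$ for some $t>0$. Then there exist a decomposition $\La=\La_1\times\cdots\times\La_n$, a unitary $u\in L(\La)$ and scalars $t_i>0$ with $t_1\cdots t_n=t$ such that $uL(\La_i)u^*=L(\G_i)^{t_i}$ for all $i$.
\end{mcor}

The class $\Cwp$ is large, as the next statement shows.

\begin{mcor}\label{Dcor}
The conclusions of Theorem \ref{A} and Corollary \ref{Bcor} hold for every icc group that is measure equivalent to a finite direct product of groups of the following types:
\begin{enumerate}
\item[a)] groups acting properly, cocompactly and non-elementarily on a CAT(0) cube complex;
\item[b)] subgroups of a finite product of hyperbolic groups whose projection to each factor is non-amenable;
\item[c)] weakly amenable groups that are non-elementary convergence groups, or that have a proper cocycle into a non-amenable unitary representation.
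\end{enumerate}
In particular, every infinite simple group of this kind gives a prime factor.
\end{mcor}

Corollary \ref{Dcor} contains the classification theorem of \cite{DHI16} quoted above, although our proof uses one of the technical results of that paper. It also contains the primeness of the factors of the Burger--Mozes groups and of $PSL_2(\mathbb Z[S^{-1}])$ proved in \cite{DHI16,CdSS17}. As far as we know, even primeness was open for general indecomposable groups of types a) and b). Theorem \ref{A} does not contain all the results of \cite{CdSS17}, since the amalgams considered there need not be weakly amenable.

\subsection{Comments on the proof of Theorem \ref{A}}
Write $M=L(\G)=P\ot Q$. The main step, Theorem \ref{tight}, concerns the group elements that carry the Fourier coefficients of the unitaries of $P$. It says that these elements lie, uniformly, close to $L^2(P)\otimes F$ for a finite dimensional subspace $F\subset L^2(Q)$.

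Suppose that this fails along a sequence of unitaries $v_n\in P$. The probability measures $|\widehat{v_n}|^2$ on $\G$ converge to a measure on the Stone--\v Cech compactification. Take the measurable functions that are invariant under right translations, and let $\cN$ be their crossed product by the left translations. We make two observations about $\cN$.

First, since $v_n$ commutes with $Q$, conjugation by $v_n$ defines a natural map into $Q$ on the finite sums in $\cN$. There is no reason for it to extend normally to $\cN$. Weak amenability nevertheless produces a completely bounded projection of $\cN$ onto $Q$. A theorem of Pisier \cite{Pi95} and Christensen--Sinclair \cite{CS95} then replaces it by a conditional expectation.

Second, take a new copy $\tilde P$ of $P$, so that $Q\ot\tilde P$ is a second copy of $L(\G)$. The group elements under consideration go to infinity in the direction of $Q$. Because of this, the functions on the second copy of $\G$ that are right invariant at infinity can be mapped equivariantly into $\cN\ot\tilde P$. Applying the conditional expectation gives an invariant state on these functions, which proper proximality forbids.

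To pass from group elements to subgroups, we use Connes' characterization of property Gamma \cite{Co76}. It shows that being close to $L^2(P)\otimes F$ is essentially a Boolean combination of conditions $\g^{-1}g\g=h$. Neumann's lemma then produces a subgroup $H$ such that $P$ and $L(H)$ intertwine into each other, and \cite[Theorem 6.1]{DHI16} completes the proof.

Several of these ideas have precedents. Weak amenability is used to produce normal functionals in \cite{OP07,Oz10,PV11}. Invariant states on algebras that are small at infinity come from \cite{Oz03,BIP18,DKEP22}. The passage from the comultiplication to centralizers is a variant of Ioana's ultrapower technique \cite{Io11}, as used in \cite{CdSS15,DHI16,Dr20}. The spectral gap of a tensor factor is exploited systematically in \cite{IM19}. What is new here is Theorem \ref{tight} and its proof.

\subsection{Terminology}
Groups are countable and discrete. We write $u_\g$ for the canonical unitaries of $L(\G)$ and $\widehat x(\g)=\tau(xu_\g^*)$ for the Fourier coefficients of $x\in L(\G)$. We identify $L^2(L(\G))$ with $\ell^2\G$.

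A tracial von Neumann algebra $(M,\tau)$ is viewed as a subspace of $L^2(M)$, on which it acts by left multiplication. Right multiplication by $y\in M$ is denoted by $R_y$. We write $\U(M)$ for the unitary group of $M$ and $E_P$ for the trace preserving conditional expectation onto a subalgebra $P$. A free ultrafilter $\omega$ on $\mathbb N$ is fixed throughout. If $t_1\cdots t_n=1$, we identify $M_1\ot\cdots\ot M_n$ with $M_1^{t_1}\ot\cdots\ot M_n^{t_n}$ as in \cite{OP03}. This identification is unique up to unitary conjugacy.

Let $\mathcal A$ be a von Neumann algebra and $\mathcal H$ a Hilbert space. For $T\in\mathcal A\ot\B(\mathcal H)$ and $a,b\in\mathcal H$, let $T_{a,b}\in\mathcal A$ be the slice of $T$ by the functional $\langle\,\cdot\,a,b\rangle$. Let $\Phi:\mathcal A\to\mathcal B$ be a unital completely positive (u.c.p.) map between von Neumann algebras, not necessarily normal. Applying $\Phi$ to matrix entries gives a u.c.p.\ map $\Phi\otimes\id:\mathcal A\ot\B(\mathcal H)\to\mathcal B\ot\B(\mathcal H)$. It satisfies $((\Phi\otimes\id)(T))_{a,b}=\Phi(T_{a,b})$ for all $a,b\in\mathcal H$, and it is bimodular over $1\otimes\B(\mathcal H)$.

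\section{Preliminary Results on Intertwining and on Groups}\label{sec:prelim}

\subsection{Popa's intertwining techniques}
For von Neumann subalgebras $A,B$ of a II$_1$ factor $M$, we write $A\prec B$ if a corner of $A$ embeds into $B$ inside $M$ in the sense of \cite{Po03}. We write $A\prec^sB$ if $Az\prec B$ for every nonzero projection $z\in A'\cap M$. We will use the following standard facts.

\begin{prop}\label{facts}
Let $M$ be a separable II$_1$ factor, and let $A,B,C,B_1,\dots,B_r$ be von Neumann subalgebras of $M$.
\begin{enumerate}
\item \cite{Po03}, \cite[Remark 3.3]{Va07}. Here $A$ may be non-unital. Suppose that $A\nprec B_j$ for all $j$. Then every group $\mathcal G\subset\U(A)$ generating $A$ contains a sequence $(w_n)$ such that $\|E_{B_j}(xw_ny)\|_2\to0$ for all $x,y\in M$ and all $j$.
\item \cite[Lemma 2.4]{DHI16}. If $A\prec B$ and the normalizer of $A$ generates $M$, then $A\prec^sB$.
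\item \cite[Lemma 3.7]{Va07}. If $A\prec B$ and $B\prec^sC$, then $A\prec C$.
\item \cite[Lemma 2.2]{CI17}. If $M=L(\G)$ and $L(H)\prec L(K)$ for subgroups $H,K\leqslant\G$, then $[H:H\cap gKg^{-1}]<\infty$ for some $g\in\G$.
\end{enumerate}
\end{prop}

\begin{theorem}[{\cite[Theorem 6.1]{DHI16}}]\label{DHI}
Let $\G$ be an icc group and let $L(\G)=M_1\ot M_2$, where $M_1,M_2$ are II$_1$ factors. Suppose that there are subgroups $H_1,H_2\leqslant\G$ with $M_i\prec^sL(H_i)$ and $L(H_i)\prec^sM_i$ for $i=1,2$. Then there exist a decomposition $\G=\G_1\times\G_2$, a unitary $u\in L(\G)$ and $t>0$ such that $M_1^t=uL(\G_1)u^*$ and $M_2^{1/t}=uL(\G_2)u^*$.
\end{theorem}

\subsection{Weak amenability and completely bounded projections}
For $\varphi:\G\to\C$, let $m_\varphi$ be the Schur multiplier on $\B(\ell^2\G)$ with kernel $\varphi(gh^{-1})$. Thus $m_\varphi(fu_g)=\varphi(g)fu_g$ for $f\in\ell^\infty\G$. The group $\G$ is \emph{weakly amenable} if there are finitely supported functions $\varphi_i$ converging to $1$ pointwise such that $\sup_i\|m_{\varphi_i}\|_{cb}<\infty$. This property passes to subgroups and to finite direct products \cite[Section 12.3]{BO08}.

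\begin{theorem}[\cite{Pi95}; see also \cite{CS95}]\label{Pisier}
Let $Q\subset\cN$ be von Neumann algebras, with $Q$ semifinite. If there is a completely bounded projection of $\cN$ onto $Q$, then there is a conditional expectation of $\cN$ onto $Q$, not necessarily normal.
\end{theorem}

\subsection{Proper proximality}\label{sec:pp}
Following \cite{BIP18}, an infinite group $\G$ is \emph{properly proximal} if there are finitely many actions on compact spaces $K_i$ and probability measures $\eta_i$ on $K_i$ with the following two properties. No $K_i$ carries an invariant probability measure. For every free ultrafilter $\mathcal V$ on $\G$ there is an $i$ such that $\lim_{\g\to\mathcal V}(\g h\eta_i-\g\eta_i)=0$ in the weak$^*$ topology for all $h\in\G$.

By \cite[Theorem 4.3]{BIP18}, this holds if and only if there is no left invariant state on the C$^*$-algebra
\[
\mathbb S(\G)=\{f\in\ell^\infty\G\ :\ f(\,\cdot\,h)-f\in c_0(\G)\text{ for all }h\in\G\}.
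\]

\begin{lem}\label{full}
Let $\G\in\Cwp$.
\begin{enumerate}
\item Every nontrivial direct factor of $\G$ belongs to $\Cwp$.
\item If $L(\G)=P\ot Q$ for II$_1$ factors $P$ and $Q$, then the C$^*$-algebra generated by the left and right actions of $Q$ on $L^2(Q)$ contains all compact operators.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\G=\G_1\times\G_2$ with $\G_1\neq1$. Then $\G_1$ is infinite, icc and weakly amenable. The map $f\mapsto f(\,\cdot\,,e)$ sends $\mathbb S(\G)$ to $\mathbb S(\G_1)$. It is $\G_1$-equivariant, and it is $\G_2$-invariant modulo $c_0(\G_1)$. A left invariant state on $\mathbb S(\G_1)$ vanishes on $c_0(\G_1)$, so it would pull back to a left invariant state on $\mathbb S(\G)$.

(2) Suppose that $Q$ has property Gamma. Then so does $L(\G)$. By \cite{Ef75} and the icc condition, there is a conjugation invariant state on $\ell^\infty\G$ vanishing on $c_0(\G)$. Its restriction to $\mathbb S(\G)$ is left invariant, which is impossible. So $Q$ does not have property Gamma, and the claim is \cite[Theorem 2.1]{Co76}.
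\end{proof}

\section{Fourier Coefficients of Tensor Factors}\label{sec:fourier}

In this section and the next, $\G$ is an icc group and $M=L(\G)=P\ot Q$, where $P$ and $Q$ are II$_1$ factors. Fix an orthonormal basis $q_1=1,q_2,q_3,\dots$ of $L^2(Q)$ consisting of elements of $Q$. Let $e_k$ be the projection of $L^2(Q)$ onto the span of $q_1,\dots,q_k$. Using $\ell^2\G=L^2(P)\otimes L^2(Q)$, define
\begin{equation}\label{beta}
\beta_k(\g)=\|(1\otimes e_k)u_\g\|_2^2=\sum_{j\leq k}\|E_P(u_\g q_j^*)\|_2^2\qquad(\g\in\G).
\end{equation}
The functions $\beta_k$ increase pointwise to $1$. For a unitary $v\in M$, let $\mu_v$ be the probability measure on $\G$ given by $\mu_v(\g)=|\widehat v(\g)|^2$. We also regard $\mu_v$ as a state on $\ell^\infty\G$. The goal of this section is the following result.

\begin{theorem}\label{tight}
If $\G\in\Cwp$, then $\displaystyle\lim_{k\to\infty}\ \inf_{v\in\U(P)}\mu_v(\beta_k)=1$.
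\end{theorem}

\subsection{The crossed product attached to a sequence of unitaries}\label{sec:N}
Fix any sequence $(v_n)$ in $\U(P)$. Put $\mu_n=\mu_{v_n}$ and consider the state $\mu=\lim_{n\to\omega}\mu_n$ on $\ell^\infty\G$.

Left and right translations extend to the abelian von Neumann algebra $(\ell^\infty\G)^{**}$. We write them as $a\mapsto a(g\,\cdot\,)$ and $a\mapsto a(\,\cdot\,h)$. Let $z\in(\ell^\infty\G)^{**}$ be the supremum of the two-sided translates of the support of $\mu$. Put
\[
A=z(\ell^\infty\G)^{**},\qquad A_0=\{a\in A\ :\ a(\,\cdot\,h)=a\text{ for all }h\in\G\}.
\]
For $f\in\ell^\infty\G$ we have
\begin{equation}\label{null}
zf=0\quad\Longleftrightarrow\quad\lim_{n\to\omega}\sum_\g\mu_n(\g)|f(g\g h)|=0\ \text{ for all }g,h\in\G.
\end{equation}

Left translations preserve $A_0$, so we can form the von Neumann algebra crossed product
\[
\cN=A_0\rtimes\G\ \subset\ A\rtimes\G=z\big((\ell^\infty\G)^{**}\rtimes\G\big).
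\]
For $B$ equal to $A_0$, $A$ or $(\ell^\infty\G)^{**}$, we realize $B\rtimes\G$ as the algebra of all matrices $X=(X_{g,h})\in B\ot\B(\ell^2\G)$ satisfying
\begin{equation}\label{cross}
X_{gk,hk}=X_{g,h}(k\,\cdot\,)\qquad\text{for all }g,h,k\in\G.
\end{equation}
Here $a\in B$ corresponds to the diagonal matrix with entries $a(g\,\cdot\,)$, and $x\in M$ corresponds to $1_B\otimes x$. In particular $Q\subset M\subset\cN$. The Fourier expansion of $X$ is $\sum_gX_gu_g$, where $X_g=X_{e,g^{-1}}$.

\subsection{A conditional expectation onto the commutant}

\begin{prop}\label{expectation}
If $\G$ is weakly amenable, then there is a conditional expectation $E:\cN\to Q$.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the Hilbert space ultrapower of $\ell^2\G$, and let $\pi:\B(\ell^2\G)\to\B(\mathcal K)$ be the diagonal representation. The restriction of $\pi$ to $\ell^\infty\G$ extends to a normal representation $\bar\pi$ of $(\ell^\infty\G)^{**}$. It is covariant for left translations with respect to $\pi(u_g)$, and for right translations with respect to $\pi(R_{u_h})$.

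Define an isometry $V:L^2(M)\to\mathcal K$ by $Vx=(v_nx)_n$ for $x\in M$. Then $VR_{u_h}=\pi(R_{u_h})V$ for all $h\in\G$. The vector $V1$ implements the state $\mu$ on $\ell^\infty\G$, so it is fixed by $\bar\pi(z)$. Since $z$ is right invariant, it follows that $\bar\pi(z)V=V$.

For a finitely supported function $\varphi$ on $\G$, define
\[
\Theta_\varphi:(\ell^\infty\G)^{**}\rtimes\G\to\B(\mathcal K),\qquad\Theta_\varphi(X)=\sum_g\varphi(g)\,\bar\pi(X_g)\pi(u_g).
\]
The sum is finite, so $\Theta_\varphi$ is normal. The reduced crossed product $\ell^\infty\G\rtimes_r\G$ is a weakly dense C$^*$-subalgebra of the domain. It is naturally isomorphic to the C$^*$-algebra generated by $\ell^\infty\G$ and the $u_g$ inside $\B(\ell^2\G)$ \cite[Proposition 5.1.3]{BO08}. Under this isomorphism, $\Theta_\varphi$ restricts to $\pi\circ m_\varphi$. Kaplansky's density theorem, applied at every matrix level, now gives
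\begin{equation}\label{cb}
\|\Theta_\varphi\|_{cb}\leq\|m_\varphi\|_{cb}.
\end{equation}

Let $X\in\cN$. Its Fourier coefficients are right invariant, so $\Theta_\varphi(X)$ commutes with all $\pi(R_{u_h})$. Hence $V^*\Theta_\varphi(X)V$ commutes with all $R_{u_h}$, and therefore belongs to $M$. We can thus define
\[
\Psi_\varphi:\cN\to Q,\qquad\Psi_\varphi(X)=E_Q\big(V^*\Theta_\varphi(X)V\big).
\]
For $y\in M\subset\cN$ we have $\Theta_\varphi(y)=\bar\pi(z)\pi(m_\varphi(y))$. So $V^*\Theta_\varphi(y)V$ is the weak limit along $\omega$ of $v_n^*m_\varphi(y)v_n$. Since $v_n$ commutes with $Q$, we have $E_Q(v_n^*xv_n)=E_Q(x)$ for all $x\in M$. Therefore
\begin{equation}\label{onM}
\Psi_\varphi(y)=E_Q(m_\varphi(y))\qquad\text{for all }y\in M.
\end{equation}

Now let $(\varphi_i)$ witness weak amenability. Then $\|m_{\varphi_i}(y)-y\|_2\to0$ for all $y\in M$. By \eqref{cb} and \eqref{onM}, any point-weak$^*$ cluster point of $(\Psi_{\varphi_i})$ is a completely bounded projection of $\cN$ onto $Q$. Theorem \ref{Pisier} gives the conclusion.
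\end{proof}

\subsection{An invariant state at infinity}
The next result does not use weak amenability.

\begin{prop}\label{state}
Suppose that $\mu(\beta_k)=0$ for all $k$, and that there is a conditional expectation $E:\cN\to Q$. Then $\mathbb S(\G)$ has a left invariant state.
\end{prop}

\begin{proof}
Let $\tilde P$ be a copy of $P$, and put
\[
N=M\ot\tilde P=P\ot Q\ot\tilde P,\qquad\tilde M=Q\ot\tilde P.
\]
Then $N=P\ot\tilde M$, and $\tilde M$ is a copy of $M=L(\G)$. Let $\tilde u_g$ be its canonical unitaries. The symbol $u_\g$ continues to denote the canonical unitaries of $M\subset N$.

A function $f\in\ell^\infty\G$ acts by multiplication on $L^2(\tilde M)\cong\ell^2\G$. Let $\tilde f=1\otimes f$ be the resulting operator on $L^2(N)=L^2(P)\otimes L^2(\tilde M)$. Note that conjugating $\tilde f$ by $\tilde u_g$ amounts to translating $f$ on the left.

Call an operator $T\in\B(L^2(N))$ \emph{negligible} if
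\[
\lim_{n\to\omega}\sum_\g\mu_n(\g)\,\big|\langle T(xu_\g y),x'u_\g y'\rangle\big|=0\qquad\text{for all }x,y,x',y'\in N.
\]
The negligible operators form a norm closed subspace. It is stable under multiplication, on either side, by the operators $R_w$ with $w\in N$.

\medskip\noindent
\emph{Step 1. If $K$ is a compact operator on $L^2(\tilde M)$, then $1\otimes K$ is negligible.}

Since $K(e_k\otimes1)\to K$ in norm, it suffices to show that
\begin{equation}\label{escape}
\lim_{n\to\omega}\sum_\g\mu_n(\g)\,\|(1\otimes e_k\otimes1)(xu_\g y)\|_2=0\qquad\text{for all }k\text{ and all }x,y\in N.
\end{equation}
The hypothesis gives $\lim_{n\to\omega}\sum_\g\mu_n(\g)\|(1\otimes K_0)u_\g\|_2=0$ for every compact operator $K_0$ on $L^2(Q)$. Taking $K_0=e_kqR_{q'}$ with $q,q'\in Q$, we obtain \eqref{escape} when $x$ and $y$ are elementary tensors in $P\ot Q\ot\tilde P$. The same then holds for finite sums of elementary tensors. The general case follows from Kaplansky's theorem and the estimate
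\[
\|xu_\g y-x_0u_\g y_0\|_2\leq\|x-x_0\|_2\|y\|+\|x_0\|\,\|y-y_0\|_2,
\]
which is uniform in $\g$.

\medskip\noindent
\emph{Step 2. If $f\in\mathbb S(\G)$, then $[\tilde f,R_w]$ is negligible for every $w\in N$.}

By the Leibniz rule, the elements $w$ with this property form a subalgebra of $N$. It contains $P$, because $\tilde f$ commutes with $R_w$ for $w\in P$. It contains every $\tilde u_h$ by Step 1, because $[f,R_{\tilde u_h}]$ is compact on $L^2(\tilde M)$. So this subalgebra is $\|\cdot\|_2$-dense in $N$. It is also $\|\cdot\|_2$-closed in $N$, since
\[
\big|\langle[\tilde f,R_w]\zeta,\zeta'\rangle\big|\leq2\|f\|\,\|\zeta\|\,\|\zeta'\|\,\|w\|_2\qquad\text{for all }w,\zeta,\zeta'\in N.
\]
Hence it is all of $N$.

\medskip\noindent
\emph{Step 3. There is a u.c.p.\ map $S:\B(L^2(N))\to(A\rtimes\G)\ot\B(L^2(\tilde P))$ which is the identity on $N$ and satisfies $S(\tilde f)\in\cN\ot\tilde P$ for all $f\in\mathbb S(\G)$.}

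For $T\in\B(\ell^2\G)$, define a matrix $s(T)$ with entries in $A$ by
\[
s(T)_{g,h}=z\cdot\big(\g\mapsto\langle Tu_{h\g},u_{g\g}\rangle\big).
\]
Let $F\subset\G$ be finite. The $F\times F$ corner of $s(T)$ is obtained by compressing $T$ to each subspace $\ell^2(F\g)$, which gives an element of $M_F(\ell^\infty\G)$, and then multiplying by $z$. These operations are u.c.p. So $s$ is a well defined u.c.p.\ map into $A\ot\B(\ell^2\G)$.

The matrix $s(T)$ satisfies \eqref{cross}, so it lies in $A\rtimes\G$. For $x\in M$ we have $\langle xu_{h\g},u_{g\g}\rangle=\widehat x(gh^{-1})$, so $s$ is the identity on $M$. Moreover,
\begin{equation}\label{right}
s(R_{u_k}^*TR_{u_k})_{g,h}=s(T)_{g,h}(\,\cdot\,k)\qquad\text{for all }g,h,k\in\G.
\end{equation}

Using $L^2(N)=\ell^2\G\otimes L^2(\tilde P)$, put $S=s\otimes\id$. This map is the identity on $N=M\ot\tilde P$. For $T\in\B(L^2(N))$ and $a,b\in\tilde P$, the $(g,h)$ entry of the slice $S(T)_{a,b}$ is
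\[
z\cdot\big(\g\mapsto\langle T(u_{h\g}\otimes a),u_{g\g}\otimes b\rangle\big).
\]
By \eqref{null}, it follows that $S$ vanishes on negligible operators.

Let $f\in\mathbb S(\G)$. By Step 2, the operator $R_{u_k}^*\tilde fR_{u_k}-\tilde f$ is negligible for every $k\in\G$. So by \eqref{right}, the entries of all slices of $S(\tilde f)$ belong to $A_0$. Thus $S(\tilde f)\in\cN\ot\B(L^2(\tilde P))$. Applying Step 2 with $w\in\tilde P$, and using that $S$ is bimodular over $1\otimes\B(L^2(\tilde P))$, we see that $S(\tilde f)$ commutes with the right action of $\tilde P$. Hence $S(\tilde f)\in\cN\ot\tilde P$.

\medskip\noindent
\emph{Step 4. Conclusion.}

The map $E\otimes\id$ is bimodular over $1\otimes\B(L^2(\tilde P))$. So it restricts to a u.c.p.\ map of $\cN\ot\tilde P$ into $Q\ot\tilde P=\tilde M$. Both $S$ and $E\otimes\id$ are the identity on $\tilde M$, so both are $\tilde M$-bimodular. It follows that
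\[
f\mapsto\tau\big((E\otimes\id)(S(\tilde f))\big)
\]
is a state on $\mathbb S(\G)$ that is unchanged when $\tilde f$ is conjugated by any $\tilde u_g$. In other words, it is left invariant.
\end{proof}

\subsection{Proof of Theorem \ref{tight}}
We first show that there are $k$ and $c>0$ such that
\begin{equation}\label{weak}
\mu_v(\beta_k)\geq c\qquad\text{for all }v\in\U(P).
\end{equation}
Otherwise we can choose $v_n\in\U(P)$ with $\mu_{v_n}(\beta_n)\leq1/n$. The $\beta_k$ are increasing, so the state $\mu$ of Section \ref{sec:N} vanishes on all of them. Propositions \ref{expectation} and \ref{state} then contradict the proper proximality of $\G$.

It remains to improve $c$ to any number less than $1$, which is a standard convexity argument. Let $\Delta:M\to M\ot M$ be the comultiplication, $\Delta(u_\g)=u_\g\otimes u_\g$. Consider the algebra
\[
\mathcal E=P\ot\B(L^2(Q))\ot M\ \supset\ M\ot M,
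\]
acting on $L^2(M\ot M)$, with its natural semifinite trace $\Tr$. Put $p_l=1\otimes e_l\otimes1\in\mathcal E$ and let $\xi$ be the vector $1\otimes1$. Then $\Tr(p_l)=l$ and $\langle T\xi,\xi\rangle=\Tr(Tp_1)$ for $T\in\mathcal E$. Also
\[
\mu_v(\beta_l)=\|p_l\Delta(v)\xi\|^2\qquad\text{for all }v\in\U(P).
\]

Let $T$ be the element of smallest $L^2(\Tr)$-norm in the weakly closed convex hull of $\{\Delta(v)^*p_k\Delta(v):v\in\U(P)\}$. Then $T$ is positive, has finite trace and commutes with $\Delta(P)$. By \eqref{weak}, $\Tr(Tp_1)\geq c$. So the directed set $\mathcal F$ of finite trace projections in $\Delta(P)'\cap\mathcal E$ contains a nonzero element.

The supremum of $\mathcal F$ commutes with every unitary of $\mathcal E$ that normalizes $\Delta(P)$. In particular it commutes with $1\otimes R_q\otimes1$ for all $q\in Q$, so it lies in $M\ot M$. It also commutes with $\Delta(P)$ and $\Delta(Q)$, hence with $\Delta(M)$. Since $\G$ is icc, $\Delta(M)'\cap(M\ot M)=\C1$. So the supremum of $\mathcal F$ is $1$.

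Given $\varepsilon>0$, choose $r\in\mathcal F$ with $\|\xi-r\xi\|\leq\varepsilon$. For all $v\in\U(P)$ and all $l$ we get
\[
\|(1-p_l)\Delta(v)\xi\|\leq\varepsilon+\|(1-p_l)r\Delta(v)\xi\|\leq\varepsilon+\Tr\big(r(1-p_l)r\big)^{1/2}.
\]
The last term does not depend on $v$, and it tends to $0$ as $l\to\infty$. \qed

\section{From Tensor Factors to Subgroups}\label{sec:subgroups}

We keep the notation of Section \ref{sec:fourier}. For a nonempty set $Y\subset\G$, put
\[
b(Y)=\sup_k\ \inf_{\g\in Y}\beta_k(\g).
\]
This quantity decreases when $Y$ grows. Since the $\beta_k$ are increasing, we also have $b(Y\cup Y')=\min(b(Y),b(Y'))$.

\begin{lem}\label{blemma}
Let $Y\subset\G$ be a nonempty set and $H\leqslant\G$ a subgroup.
\begin{enumerate}
\item $b(gYh)=b(Y)$ for all $g,h\in\G$.
\item If $b(H)>0$, then $L(H)\prec P$. If $b(H)=1$, then $L(H)\prec^sP$.
\end{enumerate}
\end{lem}

\begin{proof}
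Let $D$ be the von Neumann subalgebra of $M^\omega$ generated by $P^\omega$ and $Q$. Then $M\subset D$ and $L^2(D)=\bigoplus_jL^2(P^\omega)q_j$. So for $x=(x_n)\in M^\omega$ we have
\begin{equation}\label{ED}
\|E_D(x)\|_2^2=\sum_j\lim_{n\to\omega}\|E_P(x_nq_j^*)\|_2^2.
\end{equation}
Comparing with \eqref{beta}, we obtain
\[
b(Y)=\min\big\{\|E_D((u_{\g_n})_n)\|_2^2\ :\ (\g_n)\text{ is a sequence in }Y\big\}.
\]
The minimum is attained by any sequence in $Y$ with $\beta_n(\g_n)\leq b(Y)+1/n$. Since $E_D$ is $M$-bimodular, (1) follows.

For (2), let $r\in L(H)'\cap M$ be a nonzero projection with $L(H)r\nprec P$. By Proposition \ref{facts}(1) and \eqref{ED}, there is a unitary $w=(u_{h_n})_n$, with $h_n\in H$, such that $E_D(w)r=E_D(wr)=0$. Hence $w\notin D$ and $b(H)<1$. If $r=1$, then $E_D(w)=0$ and $b(H)=0$.
\end{proof}

The next lemma is a consequence of Neumann's theorem that a group is not a finite union of cosets of subgroups of infinite index \cite{Ne54}.

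\begin{lem}\label{cosets}
Let $Y\subset\G$ be a nonempty Boolean combination of finitely many right cosets of subgroups. Then there are subgroups $H_1,\dots,H_r$, elements $\g_1,\dots,\g_r\in\G$ and a finite set $F\subset\G$ such that
\[
Y\subset H_1\g_1\cup\dots\cup H_r\g_r\subset FY.
\]
\end{lem}

\begin{proof}
A nonempty intersection of right cosets is a right coset. So $Y$ is a finite union of sets of the form $H\g\setminus(K_1g_1\cup\dots\cup K_mg_m)$, where $K_i\leqslant H$ and $K_ig_i\subset H\g$. We may split $H\g$ into cosets of the intersection of those $K_i$ that have finite index in $H$. Each of these smaller cosets is either contained in or disjoint from each $K_ig_i$ with $K_i$ of finite index. It is therefore enough to treat a single set $Y$ of the above form in which all the $K_i$ have infinite index in $H$.

By Neumann's theorem, we can choose inductively $f_0,\dots,f_m\in H$ lying in pairwise distinct right cosets of each $K_i$. Let $x\in H\g$. Each coset $K_ig_i$ contains at most one of the $m+1$ elements $f_0x,\dots,f_mx$, so one of these elements lies in $Y$. Thus $Y\subset H\g\subset\{f_0^{-1},\dots,f_m^{-1}\}Y$.
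\end{proof}

\begin{theorem}\label{subgroup}
If $\G\in\Cwp$, then there is a subgroup $H\leqslant\G$ such that $P\prec^sL(H)$ and $L(H)\prec^sP$.
\end{theorem}

\begin{proof}
We first show that each $\beta_k$ is a uniform limit of linear combinations of indicator functions of right cosets. By Lemma \ref{full}(2), the projection $1\otimes e_k$ is a norm limit of finite sums of operators $xR_y$ with $x,y\in Q$. So $\beta_k$ is a uniform limit of finite sums of functions
\[
\g\mapsto\langle xu_\g y,u_\g\rangle=\tau(u_\g^*xu_\g y).
\]
Such a function is bounded by $\|x\|_2\|y\|_2$. Approximating $x$ and $y$ in $\ell^2\G$, we see that it is a uniform limit of linear combinations of the functions $\g\mapsto\tau(u_\g^*u_gu_\g u_h)$, with $g,h\in\G$. The latter is the indicator function of $\{\g:\g^{-1}g\g=h^{-1}\}$. This set is either empty or a right coset of the centralizer of $g$.

Let $0<\delta\leq1/4$. By Theorem \ref{tight}, there is $k$ such that $\mu_v(1-\beta_k)\leq\delta/2$ for all $v\in\U(P)$. Hence
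\[
\mu_v(\{\beta_k\geq1-\delta\})\geq1/2\qquad\text{for all }v\in\U(P).
\]
Choose a real linear combination $\psi$ of indicator functions of right cosets with $\|\psi-\beta_k\|_\infty<\delta$, and put $Y=\{\psi>1-2\delta\}$. Then $Y$ is a Boolean combination of finitely many right cosets, and
\[
\{\beta_k\geq1-\delta\}\subset Y\subset\{\beta_k\geq1-3\delta\}.
\]

Let $H_1\g_1,\dots,H_r\g_r$ be the cosets provided by Lemma \ref{cosets}. By Lemma \ref{blemma}(1), $b(H_j)\geq b(Y)\geq1-3\delta$ for all $j$. On the other hand,
\[
\sum_{j=1}^r\|E_{L(H_j)}(vu_{\g_j}^*)\|_2^2=\sum_{j=1}^r\mu_v(H_j\g_j)\geq\mu_v(Y)\geq\frac12\qquad\text{for all }v\in\U(P).
\]
By Proposition \ref{facts}(1), $P\prec L(H_j)$ for some $j$. The normalizer of $P$ generates $M$, so $P\prec^sL(H_j)$ by Proposition \ref{facts}(2). We have thus found, for every $\delta\in(0,1/4]$, a subgroup $H_\delta$ with
\[
P\prec^sL(H_\delta)\qquad\text{and}\qquad b(H_\delta)\geq1-3\delta.
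\]

Put $H=H_{1/4}$. Then $b(H)>0$, so $L(H)\prec P$ by Lemma \ref{blemma}(2). For every $\delta$, Proposition \ref{facts}(3) gives $L(H)\prec L(H_\delta)$. By Proposition \ref{facts}(4), $H$ is then covered by finitely many two-sided translates of $H_\delta$. So $b(H)\geq1-3\delta$ for all $\delta$, that is, $b(H)=1$. By Lemma \ref{blemma}(2), $L(H)\prec^sP$.
\end{proof}

\section{Classification of Tensor Product Decompositions}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose first that $n=2$. Apply Theorem \ref{subgroup} with $(P,Q)=(M_1,M_2)$ and with $(P,Q)=(M_2,M_1)$. We obtain subgroups $H_1,H_2$ satisfying the hypotheses of Theorem \ref{DHI}, and the conclusion follows.

For $n>2$, apply this case to $M_1$ and $M_2\ot\cdots\ot M_n$. We get $\G=\G_1\times\G'$, a unitary $u$ and $t>0$ such that
\[
uL(\G_1)u^*=M_1^t,\qquad uL(\G')u^*=M_2^{1/t}\ot M_3\ot\cdots\ot M_n.
\]
By Lemma \ref{full}(1), $\G'\in\Cwp$, and we conclude by induction.
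\end{proof}

\begin{proof}[Proof of Corollary \ref{Bcor}]
Nontrivial direct factors of an icc group are infinite and icc. So (1) is immediate from Theorem \ref{A}.

For (2), by Theorem \ref{A} it suffices to show that two decompositions $\G=\prod_i\G_i=\prod_j\La_j$ satisfy $\G=\prod_{i,j}(\G_i\cap\La_j)$. Let $x\in\G_i$ and let $x_j$ be its component in $\La_j$. Every element commuting with $x$ commutes with each $x_j$. So $x_j$ centralizes $\prod_{l\neq i}\G_l$. The center of $\G$ is trivial, hence $x_j\in\G_i$. Thus $\G_i=\prod_j(\G_i\cap\La_j)$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Ccor}]
The group $\G=\G_1\times\cdots\times\G_n$ belongs to $\Cwp$, since proper proximality passes to finite direct products \cite{BIP18}. The group $\La$ is icc because $L(\La)$ is a II$_1$ factor.

A group is weakly amenable if and only if its von Neumann algebra has the weak$^*$ completely bounded approximation property \cite[Section 12.3]{BO08}. This property passes to amplifications, so $\La$ is weakly amenable. Groups with stably isomorphic factors are von Neumann equivalent, and proper proximality is an invariant of von Neumann equivalence \cite{IPR19}. Hence $\La\in\Cwp$.

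It remains to apply Theorem \ref{A} to $L(\La)=L(\G_1)^t\ot L(\G_2)\ot\cdots\ot L(\G_n)$.
\end{proof}

\section{Applications to Prime Factors}

\begin{proof}[Proof of Corollary \ref{Dcor}]
Weak amenability and proper proximality pass to finite direct products. Both are invariants of measure equivalence, by \cite{Jo15} and \cite{IPR19} respectively. So it suffices to check that the groups listed have both properties.

a) These groups are weakly amenable by \cite{GH10,Mi08} and properly proximal by \cite{HHL20}.

b) Let $\G\leqslant G_1\times\cdots\times G_n$, with the $G_i$ hyperbolic. Hyperbolic groups are weakly amenable \cite{Oz07}, hence so is $\G$.

We check the definition of proper proximality from Section \ref{sec:pp}. Let $K_i$ be the Gromov boundary of $G_i$ and let $\eta_i$ be any non-atomic probability measure on $K_i$. A non-amenable subgroup of $G_i$ preserves no probability measure on $K_i$, so neither does $\G$. Let $\mathcal V$ be a free ultrafilter on $\G$. For some $i$, the $i$-th coordinate of $\g$ converges along $\mathcal V$ to a point $x\in K_i$. By the convergence property of the boundary action, $\g\eta$ converges along $\mathcal V$ to the Dirac mass at $x$ for every non-atomic probability measure $\eta$ on $K_i$. Taking $\eta=\eta_i$ and $\eta=h\eta_i$ gives the required condition.

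c) These groups are properly proximal by \cite{BIP18}.

Finally, an infinite simple group is icc and directly indecomposable, so Corollary \ref{Bcor}(1) applies to it.
\end{proof}

\begin{Remarks}
(1) Proper proximality cannot be dropped from Theorem \ref{A}. The group of finitary even permutations of $\mathbb N$ is simple and amenable, and its factor is the hyperfinite II$_1$ factor, which is not prime. Indecomposable amalgams with McDuff factors are given in \cite{CdSS17}.

(2) Weak amenability enters the proof only through Proposition \ref{expectation}. So the conclusion of Theorem \ref{subgroup} holds for any icc properly proximal group, as soon as the expectation of Proposition \ref{expectation} exists for every sequence of unitaries of $P$.

(3) Our argument uses that $P$ and $Q$ generate $L(\G)$. It says nothing about arbitrary commuting subalgebras, and it does not address the strong solidity conjecture stated at the end of \cite{CdSS17}.
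\end{Remarks}

We have not been able to remove the approximation hypothesis, and we leave this as a conjecture.

\begin{conj}
Theorem \ref{A} holds for every icc properly proximal group.
\end{conj}

\end{document}
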